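\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\m}{\operatorname{Leb}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\eps}{\epsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\title[Attractors with full measure basins]{Attractors with full Lebesgue measure basins for generic three-dimensional flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for a $C^1$ generic three-dimensional flow, Lebesgue almost every point lies in the basin of a hyperbolic or singular-hyperbolic attractor. Nothing is assumed about the number of sinks. We also prove that every Lyapunov stable chain recurrence class of such a flow containing a singularity or a periodic orbit is one of these attractors. As a corollary, the hyperbolic attractors of a $C^1$ generic surface diffeomorphism attract almost every point. These results remove the exceptional case from the full measure statements of \cite{A}, \cite{ARS}, \cite{M}.
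\end{abstract}

\maketitle

\section{Introduction}

\noindent
Araujo \cite{A} found an alternative for $C^1$ generic surface diffeomorphisms: either there are infinitely many sinks, or finitely many hyperbolic attractors attract Lebesgue almost every point. It was carried over to nonsingular three-dimensional flows in \cite{AMS}. Arbieto, Rojas and Santiago \cite{ARS} and Morales \cite{M} treated flows with singularities, where singular-hyperbolic attractors must be allowed. Crovisier and Yang \cite{CY2} added that the attractors are robust. None of these results describes the typical orbit when there are infinitely many sinks. Here we prove that the basins have full measure in that case too. We begin with the definitions.

A {\em three-dimensional flow} is a $C^1$ vector field $X$ on a closed connected Riemannian $3$-manifold $M$. We write $X_t$ for its flow and $\m$ for the normalized volume. A property is {\em generic} if it holds on a residual set for the $C^1$ topology. A {\em critical element} is a singularity or a periodic orbit. An {\em attractor} is a compact transitive set equal to $\bigcap_{t\geq0}X_t(U)$ for one of its neighborhoods $U$. Its {\em basin} is the open set of points whose omega-limit set it contains. Sinks count as hyperbolic attractors. An attractor is {\em singular-hyperbolic} if its singularities are hyperbolic and it has a dominated splitting $E\oplus F$ such that vectors in $E$ are uniformly contracted and area in $F$ is uniformly expanded.

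\begin{thmA}
For a $C^1$ generic three-dimensional flow, the union of the basins of the hyperbolic and singular-hyperbolic attractors has full Lebesgue measure. In particular it is open and dense.
\end{thmA}

For these flows, this is the generic form of Thom's conjecture that almost every orbit goes to an attractor \cite[Problem 26]{PP}; see also \cite[Question 1]{BLY}. The dimension cannot be raised, since there are locally generic diffeomorphisms of $3$-manifolds without attractors \cite{BLY}, and they can be suspended. We do not prove that the number of attractors is finite. Whether a generic three-dimensional flow can have infinitely many sinks remains open.

A compact invariant set is {\em Lyapunov stable} if it has arbitrarily small forward invariant neighborhoods. Potrie \cite{Po} proved that a Lyapunov stable homoclinic class of a generic surface diffeomorphism is a hyperbolic attractor, provided it has a dissipative periodic point. Our second result needs no dissipation and allows singularities.

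\begin{thmB}
For a $C^1$ generic three-dimensional flow, every Lyapunov stable chain recurrence class containing a critical element is a hyperbolic or singular-hyperbolic attractor.
\end{thmB}

\begin{corollary}
For a $C^1$ generic diffeomorphism of a closed surface, the union of the basins of the hyperbolic attractors has full Lebesgue measure.
\end{corollary}

\begin{proof}
The measure of this union is a lower semicontinuous function of the diffeomorphism, so it suffices that it be full on a dense set. Suspend a smooth diffeomorphism and approximate the suspension by a flow satisfying Theorem A. The return map is $C^1$ close to the diffeomorphism, and it has the required property by Fubini's theorem.
\end{proof}

The proof has three parts. Theorem \ref{sep} shows that unstable separatrices reach attractors. Theorem \ref{trap} creates sinks that catch almost all the volume staying away from dominated orbits. Theorem \ref{kick} sends to attractors the volume that comes near a hyperbolic set.

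Several tools are adapted from earlier work. Lemma \ref{pugh} is a planar form of Pugh's algebraic lemma \cite{Pu}. The shortcuts in Lemma \ref{short} and the towers in Lemma \ref{tower} follow Hayashi \cite{H} and Bonatti and Crovisier \cite{BC}. Lemma \ref{round} rests on the Ma\~n\'e--Bochi exchange of directions \cite{BV}, and Lemma \ref{potrie} is a version of the argument in \cite{Po}. Contracting most of the volume along towers appears in \cite{AB} and, for the $C^0$ topology, in \cite{AA}. Our count of refined squares is related to \cite{BDD}. The main new ingredients are Lemma \ref{zero} and the random partition in Theorem \ref{trap}.

\section{Proof of theorems A and B}

\noindent
We work in a bounded set of vector fields, with $\|\nabla Y\|\leq A$. The letter $C$ denotes constants depending only on $A$. For small $\eps>0$, an {\em $\eps$-perturbation} is one of $C^1$ size at most $C\eps$. Smooth means $C^\infty$. A {\em trapping region} is a compact domain on whose boundary the field points inward.

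Call a hyperbolic or singular-hyperbolic attractor {\em robust} if it has a trapping region in which the maximal invariant set of every nearby flow is again such an attractor. Let $W^+(X)$ be the union of the basins of the robust attractors, and let $W^-(X)=W^+(-X)$. A compact subset of $W^+(X)$ lies in $W^+(Y)$ for all $Y$ near $X$. Hence $\m(W^+(X))$ is lower semicontinuous in $X$.

Let $P_t$ be the linear Poincar\'e flow, which is $DX_t$ followed by projection on the plane normal to $X$. Let $\bar P_t=|\det P_t|^{-1/2}P_t$. A regular orbit is {\em $m$-dominated} if it carries invariant normal line fields $E,F$ with $\|P_m|E\|\leq\frac12\|P_m|F\|$ at all its points. This property passes to limits of orbits and of flows. An invariant set is {\em dominated} if its regular orbits are $m$-dominated for a common $m$.

A {\em separatrix} is a connected component of $W^u(c)\setminus c$, where $c$ is a critical element of saddle type. The {\em mean divergence} of an invariant probability $\mu$ is $\int\di X\,d\mu$, and likewise for a periodic orbit. We write $J(z)$ for the set of limits $\lim X_{t_n}(z_n)$ with $z_n\to z$ and $t_n\to\infty$.

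We use the following properties of a generic $X$.
\begin{itemize}
\item[(G1)] $X$ is Kupka--Smale. Each singularity has simple eigenvalues and nonzero divergence, and no two of its eigenvalues have opposite real parts.
\item[(G2)] The closure of a separatrix contains every point chain attainable from it. So it contains a {\em quasi-attractor}, that is, a chain recurrence class which is an intersection of trapping regions. A class containing a periodic orbit is its homoclinic class. If a nontrivial class contains a singularity, each branch of its one-dimensional invariant manifold is dense in the class. Hence a chain transitive set strictly containing a singularity is a class. See \cite{BC} and \cite[Section 8]{CY1}.
\item[(G3)] A nonsingular dominated chain transitive set is hyperbolic \cite[Lemma 3.1]{BGY}. So is any nonsingular compact dominated set without sinks or sources, since all its ergodic measures are then of saddle type. A dominated quasi-attractor is a robust attractor, by \cite[Theorem A]{CY1}, \cite[Theorem C]{GY} and \cite[Theorem A]{CY2}.
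\item[(G4)] If a separatrix misses $W^+(X)$, then its continuation misses $W^+(Y)$ for all $Y$ near $X$. This is generic because meeting $W^+$ is an open condition.
\end{itemize}
We also use the connecting lemma \cite{H}, \cite{WX}: if a separatrix accumulates on a noncritical point of a stable manifold, an arbitrarily small perturbation makes them meet. The new flow can be taken smooth, and linear near a given singularity, because a further small perturbation restores the connection. For smooth flows we use three more facts.
\begin{itemize}
\item[(S1)] Let $\mu$ be ergodic, not supported on a critical element, with a negative and a positive exponent. Then there are periodic saddles $q$, with mean divergence arbitrarily close to that of $\mu$, such that $W^s(q)$ meets the Pesin unstable manifold of a $\mu$-typical point. This is Katok's closing lemma \cite{K}, extended to flows in \cite{LY}, \cite{LLL}. The orbit $q$ follows a long typical segment in Lyapunov charts, and its stable manifold crosses the first chart.
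\item[(S2)] A hyperbolic or singular-hyperbolic attractor other than $M$ has zero volume, and almost every orbit in its basin accumulates on all of it \cite{BR}, \cite{AAPP}, \cite{APPV}.
\item[(S3)] The stable curves of a locally maximal hyperbolic set of a smooth surface diffeomorphism extend to a locally invariant $C^1$ foliation near the set, and distortion along unstable curves is bounded \cite{PT}.
\end{itemize}

Our perturbations are built in flow boxes. Let $Y$ be smooth and let $\Sigma$ be a transversal disc with coordinates in $\mathbb R^2$. For $v\in\Sigma$, let $|w|_{v,t}$ be the length of the normal component of $DY_t(v)w$.

\begin{lemma}\label{box}
Given $Y,\Sigma,T,\eps$, there is $r>0$ with the following property. Let $\xi_t$ be a time-dependent field with compact support inside $\Sigma\times[0,T]$, near which $(v,t)\mapsto Y_t(v)$ is injective. Suppose that $|\xi|,|\partial_t\xi|\leq r$ and $\|D\xi_t(v)\|_{v,t}\leq\eps$. Then there is an $\eps$-perturbation, supported on the image of $\supp\xi$ and of $C^0$ size $O(\sup|\xi|)$, whose orbits there are the curves $Y_t(v(t))$ with $\dot v=\xi_t(v)$.
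\end{lemma}

\begin{proof}
Write $DY_t\,\xi_t=n+bY$ with $n\perp Y$, and put $Z=n/(1+b)$. Then $Y+Z=(Y+DY_t\,\xi_t)/(1+b)$, which gives the orbits. In the derivative of $Z$, the only term which is not $O(|\xi|+|\partial_t\xi|)$ is the normal component of $DY_t\,D\xi_t$.
\end{proof}

Discs will be so small that the norms $|\cdot|_{v,t}$ agree up to a factor $2$ as $v$ varies. We then write $|\cdot|_t$.

An {\em $\eps$-control} along an orbit segment is a family of trace-free matrices $B_t$ with $\|B_t\|_t\leq\eps$. We denote its flow by $\Phi_t$. After multiplication by a bump function on a $|\cdot|_t$-ball, Lemma \ref{box} realizes it in a thin tube, and $P_t$ becomes $P_t\Phi_t$. By \cite[Proposition 3.1]{BV} there is $m=m(\eps)$ such that, for unit normal vectors $u,s$,
\begin{equation}\label{swap}
|P_mu|\leq2|P_ms|\quad\Longrightarrow\quad\Phi_mu\in\mathbb Rs\ \mbox{ for some $\eps$-control.}
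\end{equation}
(That result concerns products of matrices. Each factor near the identity is produced by a control in unit time.)

\begin{lemma}\label{round}
Let $U_0$ be an open set containing the singularities of $X$, and suppose that no orbit avoiding $U_0$ is $m(\eps)$-dominated. Then there is $K$ such that, for $Y$ near $X$, every orbit segment avoiding $U_0$ has an $\eps$-control with $\|\bar P_t\Phi_t\|\leq K$ for all $t$.
\end{lemma}

\begin{proof}
We first show that, on a segment of large length $\ell$, any unit vector $u$ has a control with $|\bar P_\ell\Phi_\ell u|\leq\frac12$. If $\|\bar P_\ell\|\leq e^{\eps\ell/2}$, contract the current direction of $u$ at rate $\eps$.

Otherwise let $s$ be the unit vector most contracted by $\bar P_\ell$, and put $g(t)=\log(|P_tu|/|P_ts|)$. On $[0,\eps\ell/8A]$ we have $g\leq\eps\ell/4$. For large $\ell$, this interval contains a time $t$ with $g(t+m)-g(t)\leq\log2$, since otherwise a limit would give an $m$-dominated orbit avoiding $U_0$. Apply \eqref{swap} at time $t$. The final length is at most $e^{Cm}e^{g(t)}\|\bar P_\ell\|^{-1}\leq e^{Cm-\eps\ell/4}$.

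Now proceed in blocks of length $\ell$, each time taking for $u$ the long axis of the product $\Pi$ obtained so far. The next product has norm at most $\frac12\|\Pi\|+e^{C\ell}/\|\Pi\|$, so the norms stay bounded.
\end{proof}

\begin{lemma}\label{pugh}
Given $L$, there is $N_0$ with the following property. Every regular point is the start, and is also the end, of an orbit segment $Y_{[0,t_2]}(x)$ with $t_2\leq N_0$ that admits a basis $e_1,e_2$ of the normal plane at $x$ and a splitting into intervals $I_1=[0,t_1]$, $I_2=[t_1,t_2]$ such that
\begin{equation}\label{budget}
\int_{I_i}\frac{\rho(t)}{|e_i|_t}\,dt\geq L\Big(1+\log\frac{|e_i|_{t_2}}{\rho(t_2)}\Big),\qquad i=1,2.
\end{equation}
Here $\rho(t)$ is the inradius of the square $[-1,1]^2$ for $|\cdot|_t$. Moreover $|e_i|_0\leq N_0\rho(0)$.
\end{lemma}

\begin{proof}
Put $G_2=2AL$, $G_1=2AL(1+G_2)$, $G=G_1+G_2$ and $N_0=2Le^G(1+G)$. Follow the given point forward (or backward) for time $N_0$. If the eccentricity of $P_t$ stays below $e^G$, take a basis which is orthonormal at the given point, and let $t_2=2t_1=N_0$.

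Otherwise stop when the eccentricity equals $e^G$. Take $e_1,e_2$ along the most expanded and most contracted directions of the segment, so they are orthogonal at both ends. Scale them so that $g=\log(|e_1|_t/|e_2|_t)$ goes from $-G_1$ to $G_2$. If $\alpha(t)$ is their angle, then $|g'|\leq2A\sin\alpha$ and $\rho=\min(|e_1|_t,|e_2|_t)\sin\alpha$. Let $t_1$ be the first zero of $g$. The first integral is at least $G_1/2A$. The second, taken from the last zero of $g$, is at least $G_2/2A$. This gives \eqref{budget}.
\end{proof}

We round $t_1,t_2$ to integers, at the cost of enlarging $L$. On a small disc $\Sigma$ at $x$ we use the coordinates given by $e_1$ (horizontal) and $e_2$ (vertical), with the sup norm. We call $Y_{[0,t_2]}(\Sigma)$ its {\em tower}. A square $Q$ has side $|Q|$, and $aQ$ is its concentric dilation. Since $|w|_t\geq\rho(t)|w|$, a field $\lambda(t)\psi(v)e_i$ satisfies the derivative bound of Lemma \ref{box} when $\lambda\leq\eps\rho/(|e_i|_t\operatorname{Lip}\psi)$. So \eqref{budget} allows two operations.

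{\em Contractions.} Fix $\theta,\omega>0$ and let $L$ be large. During $I_i$ we can contract the $i$-th coordinate of a small rectangle $Q$ affinely towards any value it takes there, by the factor $\theta\rho(t_2)/|e_i|_{t_2}$. The support exceeds $Q$ only by a frame of relative width $\omega$. Any fixed number of such contractions fit one after another in $I_i$. After a horizontal and a vertical one, a square $Q$ has diameter at most $2\theta\rho(t_2)|Q|$ for $|\cdot|_{t_2}$.

{\em Steps.} A step at the integer level $t$ moves a point $v$ to $v'$ during $(t,t+1)$. It is realized by an $\eps$-perturbation supported over its {\em ball}, the $|\cdot|_t$-ball of center $v$ and radius $|v'-v|_t/\eps$. A horizontal segment of length $\ell$ can be traversed during $I_1$, and a vertical one during $I_2$, in steps of size at most $C\ell\rho(t)/L$. Half of the integral in \eqref{budget} suffices for this.

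\begin{lemma}\label{short}
Let $\Sigma$ be a small disc with an embedded tower, and let $U\subset\inte\Sigma$ be open. Consider a finite pseudo-orbit with endpoints outside the tower. In each of the following cases, an $\eps$-perturbation supported over $U$ removes all its jumps in the tower. Parts of the pseudo-orbit may be deleted, but the endpoints are kept.
\begin{itemize}
\item[(a)] The jumps are steps, and there is a $\frac1{10}$-Lipschitz function $\ell$ on $U$ with $0<\ell\leq\frac1{10}\dist(\cdot,\partial U)$ such that the following holds. Each nontrivial step starts at some $v\in U$ and has size at most $\kappa\ell(v)\rho(t)$, and at most $c_0$ passages are within $\ell(v)$ of $v$ at that level. Here $\kappa$ is small, depending on $c_0$ and $\eps$. In this case the support is within $\ell(v)$ of the nontrivial steps.
\item[(b)] Each jump goes from some $a\in U$ to a point within $10^{-3}\dist(a,\partial U)$ of $a$, and $L$ is large, depending on $\eps$.
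\end{itemize}
\end{lemma}

\begin{proof}
(a) Regard a passage without a jump as a step whose ball is a point. Suppose two balls at the same level meet, with radii $r,r'$. Replace the two steps by one step, from the start of the earlier to the end of the later, and delete everything between them. The new radius is at most $2(r+r')/\eps$. By induction, each ball descends from at most $c_0$ original steps, because its radius stays below $(C/\eps)^{c_0+1}\kappa\ell\rho$, which is much smaller than $\ell\rho$. When no two balls meet, realize all the steps.

(b) Partition $U$ into the maximal dyadic squares with $|Q|\leq\dist(Q,\partial U)/100$. Whenever two passages arrive in the same square, jump from the first arrival to the later departure and delete what lies between. At the end each square $Q$ has at most one arrival. Replace its jump by horizontal and then vertical steps inside $3Q$. Now (a) applies with $\ell=10^{-3}\dist(\cdot,\partial U)$ and an absolute $c_0$.
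\end{proof}

The proof is unaffected by jumps or perturbations elsewhere, or by perturbations at levels without steps. In particular it can be applied to several disjoint towers in turn.

\begin{lemma}\label{pack}
Given $p$ points in the plane, call a dyadic square {\em occupied} if it contains one of them. Let $n_k(Q)$ be the number of occupied subsquares of $Q$ of side $2^{-k}|Q|$. Then $\sum_Q(n_k(Q)-1)\leq kp$, where the sum is over all occupied squares.
\end{lemma}

\begin{proof}
Let $M_j\leq p$ be the number of occupied squares of side $2^{-j}$. The sum is $\sum_j(M_{j+k}-M_j)$, which telescopes.
\end{proof}

The next two lemmas lead a given orbit into a sink.

\begin{lemma}\label{potrie}
Given $\eps$, there is $\pi_0$ with the following property. Let $q$ be a periodic saddle of a smooth flow, with period $\pi\geq\pi_0$ and mean divergence at most $\eps$. Suppose that $q$ is not $m(\eps)$-dominated, and let $w\in W^s(q)$. Then an $\eps$-perturbation, supported arbitrarily near $q$, puts $w$ in the basin of a sink.
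\end{lemma}

\begin{proof}
At each integer time along $q$, insert a radial contraction by $e^{-\eps}$ in a tiny ball, using coordinates in which $W^s(q)$ is straight. Then $w$ still converges to $q$, and the multipliers satisfy $|\lambda^s\lambda^u|\leq e^{-\eps\pi/2}$. If $q$ is now a sink we are done, so assume $|\lambda^u|\geq1$.

Take unit eigenvectors $u,s$ at a point where $|P_mu|\leq2|P_ms|$. There is a control $\Phi$ with $\Phi u\in\mathbb Rs$ whose entries in the basis $u,s$ are bounded by some $K(\eps)$. Indeed, use a rotation if the angle between $u$ and $s$ is less than $\eps$, and \eqref{swap} otherwise. With $B=P_\pi\Phi$ and $\tilde u=\lambda^uu$, we get
$$
B\tilde u=c\lambda^s\lambda^us,\qquad Bs=a\tilde u+b\lambda^ss,\qquad |a|,|b|,|c|\leq K.
$$
For large $\pi_0$, the map $B$ sends the box $[-2K,2K]\tilde u+[-1,1]s$ into its half.

Take a passage of $w$ at a very small distance $d$ from $q$. Realize $\Phi$ on a ball containing the box scaled by $2d$. The support has radius at most $K'(\eps)|\lambda^u|d$. The earlier passages are at distance at least $d/2|\lambda^s|$, which is much larger. So the orbit of $w$ enters the box, and there the return map is a contraction.
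\end{proof}

\begin{lemma}\label{zero}
Let $Y$ be smooth, let $z$ be a point of a separatrix $\gamma$, and let $\mu$ be an ergodic measure supported in $J(z)$. Suppose that $\mu$ is not supported on a critical element and has no positive Lyapunov exponent. Then, for every $\eps$, there is an $\eps$-perturbation for which $\gamma$ meets the basin of a sink.
\end{lemma}

\begin{proof}
Let $N_1$ bound the height of the towers in Lemma \ref{short}(b). All towers below, except one based at $z$, are chosen disjoint from the closure of $\{Y_t(z):t\leq N_1\}$. This is possible because $\mu$ gives measure zero to every orbit.

\step{Step 1: approaching a typical orbit.}
Fix a disc $\Sigma_0$ as in Lemma \ref{short}(b), centered at a point of $\supp\mu$, whose flow box is embedded up to time $N_1+1$. Call a crossing of its central half a {\em visit}, and let $\beta>0$ be the frequency of visits. Put
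$$
\kappa=\min(\eps,10^{-4}),\qquad c=\kappa\beta/10,\qquad c_1=c/(A+c).
$$
Choose $n_0$ so that $Y_{n_0}$ is ergodic and $\int\log(2\|DY_{n_0}\|)\,d\mu<cn_0$. There is $C_0$ such that all points $p$ outside a set of measure $c_1/5$ satisfy:
\begin{itemize}
\item[(a)] $\prod_{i<j}2\|DY_{n_0}(Y_{in_0}p)\|\leq C_0e^{cjn_0}$ for all $j$, and $p$ makes at least $\beta t/2-C_0$ visits in $[0,t]$, for all $t$.
\end{itemize}
Consider an orbit starting at a small distance $d$ from $p$. At each visit of $p$, except perhaps the first, multiply its displacement from the orbit of $p$ by $1-\kappa$. The transversal part is changed by a jump, and the part along the flow by resetting time. Scalars commute with $DY_t$. So, over a block of length $n_0$, the displacement is multiplied by at most $2\|DY_{n_0}\|$ times these factors. By (a),
\begin{equation}\label{approach}
\mbox{the displacement at time $t$ is at most }C_1de^{-2ct},
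\end{equation}
where $C_1$ depends only on the choices made so far. The same holds if the factors are radial contractions equal to $1-\kappa$ near the orbit of $p$, or if such contractions are added to the jumps.

\step{Step 2: choosing the orbit.}
For large $\tau$, let $\delta(p)=\min_{1\leq t\leq\tau}\dist(p,Y_tp)$. Along a typical orbit, $\log\delta(Y_tp)$ is $A$-Lipschitz and is $o(t)$. So $\log\delta(Y_tp)+ct$ grows at mean rate $c$ and at rate at most $A+c$. The times at which it is no larger than at every later time therefore have lower density at least $c_1$. Thus a set of measure at least $c_1$ satisfies:
\begin{itemize}
\item[(b)] $\delta(Y_tp)\geq e^{-ct}\delta(p)$ for all $t\geq0$.
\end{itemize}

Choose $\eta$ small compared with $c_1$, then $\theta$ very small, then $L$ large. By Lemma \ref{pugh} and Vitali's theorem, there are finitely many small discs $\Sigma$ with embedded towers such that disjoint flow boxes $Y_{[t_2,t_2+b]}(\Sigma)$, $b\leq1$, cover all but $c_1/5$ of $\mu$. For $p$ in such a box, let $x\in\Sigma$ be the point below it. Let $r_0$ be the distance from $x$ to the nearest of its returns to $\Sigma$ during $(0,\tau+1]$. By recurrence, $r_0\to0$ in measure as $\tau\to\infty$. We claim that, outside a set of measure $C\eta\log(1/\eta)<c_1/5$:
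\begin{itemize}
\item[(c)] there is $r\in[r_0,2r_0]$ such that none of these returns is at a distance from $x$ lying in $(r,(1+\eta)r]$.
\end{itemize}
Cut a typical orbit into time intervals of length $\tau+1$. Consider the $n$ crossings of $\Sigma$ in two consecutive intervals. To each crossing $x$ in the first interval, attach the dyadic square $Q\ni x$ with $r_0/4\leq|Q|<r_0/2$. Different crossings get different squares. If (c) fails at $x$, then $30Q$ meets at least $1/C\eta$ occupied squares of side $2^{-k}|Q|$, where $2^{-k}$ is comparable to $\eta$. By Lemma \ref{pack}, this happens for at most $C\eta kn$ squares. The ergodic theorem gives the claim.

Finally, fix a large $t_0$, depending on these discs. Outside a further set of measure $c_1/5$, the number $r_0$ tends to zero as $\tau\to\infty$, and the segment $Y_{[0,2t_0]}(x)$ does not return within a fixed distance of itself. So for large $\tau$ we can pick $p\in\supp\mu$, off the orbit of $z$, with all these properties. By the definition of $r_0$,
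\begin{equation}\label{clear}
\rho(t_2)r\leq C\delta(p).
\end{equation}

\step{Step 3: closing the orbit and bringing in the separatrix.}
Let $R$ be the square of radius $r$ about $x$, and put $R_j=(1+j\eta/10)R$. Let $y$ be the first return of $x$ to $R$. By (c), the returns before $y$ miss $R_{10}$. In the second halves of $I_1$ and $I_2$, perform a horizontal and a vertical contraction of $R_2$, supported in $R_3$. Choose their center $x'$ so that $y$ is sent to $x$. This creates a periodic orbit $q$ through $p$, whose period tends to infinity with $\tau$.

Take a disc $\Sigma_1$ at $z$ so small that its tower misses $q$ and the other towers. Since $x\in J(z)$, there is a pseudo-orbit of $Y$ that starts on $\gamma$, makes one tiny jump at $z$, and reaches $R$. Stop it at its first crossing $a$ of $R_5$. We move this last passage into $R_2$, using the first halves of $I_1$ and $I_2$.
\begin{itemize}
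\item If $a\in R_2$, do nothing.
\item If $a\notin R_2$ but its height is within the range of $R_2$, move it horizontally to $\partial R_2$.
\item Otherwise move it horizontally to the vertical line through $x'$. The horizontal contraction fixes it there. Then move it vertically to $\partial R_2$.
\end{itemize}
All these steps lie outside $\inte R_2$, while $q$ stays over $R$.

Partition $\inte R_9$ into Whitney squares of side at most $10^{-3}\eta r$. Shortcut the earlier passages as in Lemma \ref{short}(b). Their steps stay outside $R_4$, so the contractions do not affect them. For large $L$, Lemma \ref{short}(a) now removes all the steps by a perturbation whose support misses the tower over $R_1$. So $q$ survives. The pseudo-orbit, whose only possible jump is the one at $z$, now passes within $C\theta\rho(t_2)r$ of $p$.

\step{Step 4: convergence.}
Consider the visits of $q$. Discard the first one and the boundedly many last ones whose flow boxes come near the tower over $R$. Just after the tower of $\Sigma_0$ at each remaining visit, insert a radial contraction by $1-\kappa$ about $q$. Take its support so small that it misses the pseudo-orbit built so far. By \eqref{approach}, $q$ is a sink when $\tau$ is large.

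Continue the pseudo-orbit, making the jumps of Step 1 at these visits. At time $t$ after $p$, its displacement is at most $CC_1\theta\rho(t_2)re^{-2ct}$. We compare this with two distances.
\begin{itemize}
\item By (b), the other crossings of $\Sigma_0$ by $q$ are at distance at least $e^{-ct}\delta(p)$. By \eqref{clear}, this is much larger when $\theta$ is small.
\item The support of the perturbation of Step 3 is at a fixed distance for $t\leq t_0$. For $t\geq t_0$, it is at distance at least a fixed multiple of $\eta r$. This is much larger when $t_0$ is large.
\end{itemize}
Each turn around $q$ at least halves the displacement, so later turns satisfy the same bounds. After finitely many jumps the pseudo-orbit is in the basin of $q$. Follow it into a trapping neighborhood of $q$ that is much thinner than all these jumps.

Let $U$ be the set of points in $\inte\Sigma_0$ whose towers miss both this neighborhood and the support from Step 3. The comparisons above show that all jumps on $\Sigma_0$ satisfy Lemma \ref{short}(b) for $U$. Apply that lemma to $U$ and then to $\Sigma_1$. The result is an orbit of $\gamma$ that converges to $q$.
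\end{proof}

We can now prove the first of the three main steps.

\begin{theorem}\label{sep}
For a generic $X$, every separatrix meets $W^+(X)$.
\end{theorem}

\begin{proof}
Suppose that a separatrix $\gamma$ misses $W^+(X)$. By (G2), its closure contains a quasi-attractor $H$. By (G3), $H$ is not dominated. If $H$ contains a singularity $\sigma$ with negative divergence, replace $\gamma$ by a separatrix of $\sigma$, whose closure is $H$. By (G4), we can fix $\eps$ so that $\gamma$ meets no basin of a sink for any $\eps$-perturbation of a flow near $X$. Let $m=m(\eps)$.

\step{Claim 1: every periodic orbit in $H$ has mean divergence at least $\eps$.}
Otherwise, $H$ being a nontrivial homoclinic class, saddles of arbitrarily long period and mean divergence less than $\eps$ are dense in $H$. The connecting lemma joins $\gamma$ to the stable manifold of any one of them. By Lemma \ref{potrie} they are all $m$-dominated. Then $H$ is dominated, a contradiction.

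\step{Claim 2.}
{\em Let $V$ be a small trapping region around $H$. Arbitrarily near $X$ there is a smooth Kupka--Smale flow $Y$ with a point $z\in\gamma\cap\inte V$ and a nonsingular ergodic measure, supported in $J(z)$, of mean divergence at most $0$.}

Suppose first that all singularities of $H$ have positive divergence. Take any such $Y$ near $X$, and any $z\in\gamma\cap\inte V$. Since $\int\det DY_n\,d\m=1$, Fatou's lemma gives $\liminf\det DY_n<\infty$ almost everywhere. So there are points $z_n\to z$ whose omega-limit sets carry measures of mean divergence at most $0$. A limit of these measures is supported in $J(z)$, and one of its ergodic components is as required.

Now let $\gamma$ be a separatrix of $\sigma$, with $\di X(\sigma)<0$. Put $X'=X$ if $\dim W^u(\sigma)=1$, and $X'=-X$ otherwise. By (G2) and the connecting lemma, $X'$ is approximated by smooth flows, linear near $\sigma$, with a homoclinic loop. The loops can be chosen to converge to $H$, to avoid the strong stable manifold and, if $X'=X$, to follow $\gamma$.

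Let the real parts of the eigenvalues be $\lambda,-\alpha\lambda,-\alpha'\lambda$, with $\lambda>0$ and $\alpha\leq\alpha'$. Take an entry section with coordinates $(x,y)$, in which $W^s_{loc}(\sigma)$ is the vertical line $x=0$ and the loop enters at $(0,y_0)$. For $x>0$, the passage near $\sigma$ is
$$
D(x,y)=(yx^{\alpha'},x^\alpha)\qquad\mbox{or}\qquad D(x,y)=x^\alpha e^{i(y-\omega\log x)},
$$
according as the eigenvalues are real or not. Let $G$ be the smooth map from the exit section to the entry section, so $G(0)=(0,y_0)$.

{\em Case $X'=X$.} Here $\alpha+\alpha'>1$. For small $b$, we make $G(0)=(b,y_0)$ and make $G\circ D$ send a box $\Pi$ about this point into its interior. If $\alpha>1$, a translation does this with $\Pi=\{|x-b|\leq b/2,\ |y-y_0|\leq b\}$.

If $\alpha<1$, take $\Pi=\{|x-b|\leq\kappa b,\ |y-y_0|\leq Kb^\alpha\}$, with $\kappa$ small and $K$ large. The set $D(\Pi)$ is within $O(b^{\alpha+\alpha'})=o(b)$ of the arc $I=D(\Pi\cap\{y=y_0\})$. So it suffices to make $G$ send both $I$ and $0$ into the line $x=b$. The arc is at distance comparable to $b^\alpha$ from $0$, and $b=o(b^\alpha)$. So a perturbation of size $O(\kappa)+o(1)$ achieves this, once $DG(0)$ makes both the position and the tangent of $I$ nearly vertical.

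In the real case, position and tangent both tend to the weak stable direction. Let $F$ be the line field along the loop given by that direction, and $E$ the one tangent to $W^s(\sigma)$. Since $H$ is not dominated, for any $m'$ the loops near $H$ have a point with $\|P_{m'}|F\|\leq2\|P_{m'}|E\|$. By \eqref{swap}, an arbitrarily small control makes $F=E$, as required.

In the complex case, choose $b$ so that $DG(0)D(b,y_0)$ is vertical. Along the local unstable manifold, $P_t$ is conformal for an unlimited time. So an arbitrarily small perturbation rotates a disc of radius $b^\alpha/4$ about the center of $I$ by any angle, and fixes the separatrix. This corrects the tangent.

In both cases the orbit $\gamma$ enters $\Pi$ and keeps returning to it.

{\em Case $X'=-X$.} Here $\alpha<1$. After a small perturbation, the first coordinate of $G\circ D$ is $x^\alpha(g(x)+o(1))$ near $(0,y_0)$. The function $g$ is a nonzero constant or a nonzero multiple of $\cos(\omega\log x+\mbox{const})$. Choose small $a<b$ of bounded ratio, and translate $G$ horizontally by $O(b^\alpha)$. We can arrange that the vertical sides of $\Pi=[a,b]\times[y_0-Kb^\alpha,y_0+Kb^\alpha]$ go to opposite sides of the band $|x|\leq b$, and that the image of $\Pi$ stays within the heights of $\Pi$.

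Then the image of each curve crossing $\Pi$ horizontally crosses $\Pi$ again and meets $x=0$. By compactness, some point of $x=0$ has all its preimages in $\Pi$. In the original direction of time, this is a point of $\gamma$ whose forward orbit keeps returning to $\Pi$.

Both configurations persist for nearby Kupka--Smale flows. For small $b$, the orbit we found stays away from singularities but spends most of its time near $\sigma$. So every measure on its omega-limit set has negative mean divergence. This proves Claim 2.

\step{Conclusion.}
Let $\mu$ be the measure of Claim 2. By Lemma \ref{zero}, either $\mu$ is supported on a periodic orbit $q$ or it has a positive exponent. In the first case, $z\in W^s(q)$ or $J(z)$ meets $W^s(q)\setminus q$. In the second case, (S1) gives a saddle $q\subset V$ with mean divergence as close to that of $\mu$ as we like, and an orbit in $W^s(q)$ that accumulates on $\supp\mu$ in the past. Either way, a pseudo-orbit with at most two arbitrarily small jumps leads from $\gamma$ into $W^s(q)$. Lemma \ref{short}(b) removes the jumps. In particular $q$ is not a sink.

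Shrinking $V$, we get smooth flows $Y_n\to X$ with saddles $q_n$ such that $W^s(q_n)$ meets $\gamma$, the mean divergence of $q_n$ is at most $1/n$, and $q_n$ converges to a chain transitive set $H'\subset H$. By Claim 1 the periods tend to infinity. By Lemma \ref{potrie}, $q_n$ is $m$-dominated, so $H'$ is dominated.

If $H'$ contains a singularity, then $H'=H$ by (G2), a contradiction. Otherwise $H'$ is hyperbolic by (G3). Then, for large $n$, the orbit $q_n$ continues to a periodic orbit of $X$ in the class of $H'$, with mean divergence less than $\eps$. This contradicts Claim 1.
\end{proof}

We turn to the volume that stays away from dominated orbits.

\begin{lemma}\label{tower}
Let $Y$ be smooth and $N\geq1$. Let $K_0$ be a compact set without singularities or periodic points of period at most $100N$. Then there is a finite disjoint union $D$ of transversal discs, with return time greater than $N$, such that $K_0\subset Y_{[-30N,30N]}(\inte D)$. The discs can be taken arbitrarily small, and within time $30N$ of any given neighborhood of $K_0$.
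\end{lemma}

\begin{proof}
Cover $K_0$ by the sets $Y_{[-1,1]}(S_i)$, where the $S_i$ are small discs with no return within time $100N$. We construct $D$ by induction on $i$, so that $S_i\subset Y_{[-29N,29N]}(\inte D)$.

Perturb the union $D$ built so far so that no injective orbit segment of length $58N$ meets $\partial D$ three times. Transversality allows this, because three boundary points and two times give five parameters for six equations.

Let $R$ be the compact set of points of the next disc $S_i$ not yet covered. The orbit of $x\in R$ meets $D$ at most twice during $[-29N,29N]$. So in each of the triples $\{1,2,3\}$, $\{4,5,6\}$, $\{7,8,9\}$ there is a $j$ for which $Y_{[(3j-1)N,(3j+1)N]}(x)$ misses $D$. Cover $R$ by the interiors of very small discs, forming three families of pairwise disjoint discs. For each disc of the $l$-th family, choose $j$ in the $l$-th triple that works for all its points, and add its image under $Y_{3jN}$ to $D$.
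\end{proof}

\begin{theorem}\label{trap}
Let $X,\eps,U_0$ be as in Lemma \ref{round}, and let $\eta>0$. There are $\pi_1>0$ and a neighborhood $\mathcal V$ of $X$ with the following property.

Let $Y\in\mathcal V$ be smooth. Let $V$ be a trapping region for $-Y$ whose maximal invariant set has zero volume. Let $O$ be an open set such that $U=O\cup\inte V$ contains $U_0$ and meets every periodic orbit of period at most $\pi_1$.

Then, for every $\delta>0$, there is a smooth $\eps$-perturbation of $Y$, of $C^0$ size less than $\delta$ and supported within $\delta$ of $M\setminus U$, such that, outside a set of volume $C\eta$, every forward orbit converges to a sink or comes within $\delta$ of $O$.
\end{theorem}

\begin{proof}
Let $K$ and $\mathcal V$ come from Lemma \ref{round}. The constants are chosen in this order: small absolute constants $\alpha$ and then $\beta$; a large integer $k$; a small $\theta$; a large $L$, with its $N_0$; and a large $N$. Put $T=300N$ and $\pi_1=2T$. Given $Y,V,O,\delta$, we then choose sections and, last of all, a tiny dyadic number $\phi$.

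\step{Step 1: sections and tubes.}
Apply Lemma \ref{tower} to the set $K_0$ of points whose orbit avoids $U$ during $[-100N,100N]$. The sets $Y_{[s,s+N_0]}(D)$ are disjoint for multiples $s$ of $N_0+1$ up to $N-N_0$. So, after shifting $D$ by a time less than $N$, we may assume $\m(Y_{[0,N_0]}(D))<\eta$. Let $\Sigma$ be a slight enlargement of $D$ with the same properties. It is disjoint from $V$.

Each disc of $\Sigma$ gets the coordinates of Lemma \ref{pugh}, scaled so that its diameter is at most $1$. We take the discs so small that the norms $|\cdot|_{v,t}$ and the Jacobian of $(v,t)\mapsto Y_t(v)$ vary by a factor at most $2$ on each of them, for $t\leq T+2$.

Call $x\in\Sigma$ {\em terminal} if its orbit meets $U$, and hence $O$, during $[0,T]$. Otherwise $Y_{150N}(x)\in K_0$, so the orbit crosses $\inte D$ at some time in $[119N,181N]$.

On each disc containing a nonterminal point, fix a control $B_t$ on $[t_2,T]$ given by Lemma \ref{round}. Let $E_t$ be the $|\cdot|_t$-ball about $0$ of radius
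$$
CK\theta\rho(t_2)e^{-\eps(t-t_2)}J_t^{1/2},
$$
where $J_t$ is the ratio of the area forms of $|\cdot|_t$ and $|\cdot|_{t_2}$. The flow of $B_t-\eps I$ keeps the $|\cdot|_{t_2}$-ball of radius $\theta\rho(t_2)$ inside $E_t$.

In the coordinates of the disc, $E_t$ is an ellipse of area $a_t\leq CK^2\theta^2e^{-2\eps(t-t_2)}$ and diameter at most $Ce^{C(t-t_2)}$. So its axes lie between $2^{-l_t}$ and $2^{l_t}$, with $l_t\leq C(1+t-t_2+\log(1/a_t))$. Therefore, summing over integers $j\in[t_2,T]$,
\begin{equation}\label{sum}
\sum_ja_jl_j\to0\quad\mbox{as }\theta\to0,\mbox{ uniformly in $L$ and $N$.}
\end{equation}

For a square $Q$ and a nonterminal $x\in Q$, the {\em tube} is $\bigcup_tY_t(x+2|Q|E_t)$. Suppose the orbit of $x$ crosses $\Sigma$ at $y=h(x)$ at a time $t\in(0,T]$, where $h$ is the holonomy. Then $t>N$. Project on $\Sigma$ the part of the tube from just before this crossing until time $N_0+2$ after it. The tube is round, and the coordinates at $y$ have eccentricity at most $CN_0$. So the projection lies in the square of center $y$ and radius
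$$
\zeta\,|\det Dh(x)|^{1/2}|Q|,\qquad\mbox{where }\zeta=e^{CN_0-\eps N}.
$$
We call this square the {\em mark} at $y$. Note that $\zeta\to0$ as $N\to\infty$.

\step{Step 2: random representatives.}
Let $\cT_0$ consist of the dyadic squares with side in $[\phi,1]$ that meet $D$. A {\em tree} is a finite family obtained from $\cT_0$ by repeatedly adding the four children of a leaf. There are at most $2^n$ trees with $n$ nodes. For a tree $\cT$ with $n$ nodes, put
$$
d_\cT(y)=\min\{|Q|:Q\in\cT,\ y\in3Q\},\qquad\mbox{so that}\quad\int_\Sigma d_\cT^{-2}\leq9n.
$$

In each square $Q$ of side at most $\phi$, take the central subsquare of side $|Q|/100$. Shift it horizontally by $0$, $|Q|/20$ or $|Q|/10$, according to the row of $Q$ modulo $3$. Choose the {\em representative} $x_Q$ uniformly in this subsquare, independently for different $Q$. Suppose $Q,Q'$ are disjoint, their sides differ by a factor at most $2$, and $2Q$ meets $2Q'$. Then the abscissae of $x_Q$ and $x_{Q'}$ differ by at least $|Q|/100$.

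The {\em obstacles} of $Q$ are the crossings of $Y_{[-T-2,T+2]}(x_Q)$ with $\Sigma$. There are at most $700$ of them. A square is {\em occupied} if it contains an obstacle of a node of $\cT$. A node $Q$ is {\em crowded} if $3Q$ contains more than $2^{k/2}$ occupied squares of side $2^{-k}|Q|$. It is {\em blocked} if $x_Q$ is nonterminal and one of the following holds.
\begin{itemize}
\item[(B1)] One of its marks, centered at $y$, has radius greater than $2^{-k}d_\cT(y)$.
\item[(B2)] For some integer $j\in[t_2,T]$, the set $x_Q+C|Q|E_j$ contains an obstacle of another node.
\end{itemize}
Both properties persist when the tree grows. We claim that the representatives can be chosen so that
\begin{equation}\label{few}
\mbox{every tree with $n$ nodes has at most $\alpha n$ crowded or blocked nodes.}
\end{equation}

By Lemma \ref{pack}, at most $Ck2^{-k/2}n\leq\alpha n/2$ nodes are crowded, whatever the representatives.

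To sum the probabilities of (B1) over $\cT$, change variables to $y=h(x)$. Each $y$ has at most $300$ such preimages $x$. For each of them, the sum of $|\det Dh(x)|^{-1}|Q|^{-2}$ over the sides $|Q|$ for which (B1) holds is a geometric series, bounded by $2\cdot4^k\zeta^2d_\cT(y)^{-2}$. So the total is at most $C4^k\zeta^2n$.

For (B2), fix a set of at most $700n$ obstacles, a disc and a time $j$. Choose $l\leq l_j+C$ so that $CE_j$ contains the square of radius $2^{-l}$ and lies in the square of radius $2^{l-2}$. Consider the nodes of a given side $s$. The obstacles in one square $q$ of side $2^{-l}s$ contribute at most $Ca_j$ to the sum of the probabilities over these nodes. If they contribute at all, then $q$ lies in a square of side $2^ls$ that is equal or adjacent to a node. (We take $\phi$ so small that $2^l\phi\leq1$.) By Lemma \ref{pack}, the number of such $q$, over all $s$, is at most $9$ times the number of nodes plus $2l$ times the number of obstacles on the disc. By \eqref{sum}, the two totals together are at most $\beta n$.

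Suppose that more than $\alpha n/2$ nodes of $\cT$ are blocked. To each node blocked through (B2), assign one node responsible for this. The resulting graph has out-degree at most one and no loops, so it is $3$-colorable. Hence there is a set $S$ of at least $\alpha n/6$ nodes, each blocked through (B1) or by a node outside $S$.

Given the representatives outside $S$, these events are independent, and their probabilities have sum at most $\beta n$. By the inequality of arithmetic and geometric means, they all occur with probability at most $(6\beta/\alpha)^{\alpha n/6}$. Summing over $S$, $\cT$ and $n$ gives at most $\sum_n4^n(6\beta/\alpha)^{\alpha n/6}$, which is less than $1$ for small $\beta$. This proves \eqref{few}.

\step{Step 3: a good partition.}
Let $f\leq\phi$ be a positive $\frac1{100}$-Lipschitz function. Form a tree by splitting every square $Q$ with $f(c_Q)<|Q|\leq\phi$, where $c_Q$ is its center. Its leaves satisfy $|Q|\leq f(c_Q)\leq2.01|Q|$. So two leaves with $4Q\cap4Q'\neq\emptyset$ have sides within a factor $2$. Moreover the number of nodes is at most $\#\cT_0+C\int f^{-2}$, where the integral is over the union of the leaves.

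Start with $f=\phi$. While some leaf $Q$ is crowded or blocked, replace $f$ by
$$
\min\big(f,\ f_0/3+|\cdot-c_Q|/100\big),\qquad f_0=f(c_Q).
$$
This splits $Q$. At distance $r$ from $c_Q$, it increases $f^{-2}$ by at most $2f_0(f_0/3+r/100)^{-3}$, whose integral over the plane is an absolute constant.

So after $j$ rounds the tree has $n\leq C_2(\#\cT_0+j)$ nodes, with $C_2$ absolute. It has at least $j$ crowded or blocked nodes, so $j\leq\alpha n$ by \eqref{few}. With $\alpha=1/2C_2$ we get $n\leq2C_2\#\cT_0$. The process therefore stops, at a tree $\cT$ with no crowded or blocked leaf.

From now on we consider only the tubes and marks of leaves. They have three properties.
\begin{itemize}
\item[(i)] Different tubes are disjoint. At a common point, the wider tube would satisfy (B2).
\item[(ii)] Each tube is embedded when $\phi$ is small. Otherwise, in the limit, a periodic orbit of period at most $\pi_1$ would avoid $U$.
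\item[(iii)] For each leaf $Q$, the marks meeting $2Q$ are covered by $2^{k/2}$ squares of side $3\cdot2^{-k}|Q|$.
\end{itemize}
For (iii), suppose such a mark has center $y$ and radius $s>2^{-k}|Q|$. Let $\hat Q\supset Q$ be the largest node with $2^{-k}|\hat Q|<s$. Then $y\in3\hat Q$, so (B1) holds, a contradiction. Hence $s\leq2^{-k}|Q|$, and (iii) follows because $Q$ is not crowded.

\step{Step 4: the perturbation.}
Choose $T_0$ so that the points still in $V$ at time $T_0$ have volume less than $\eta$. Every other orbit meets $O$ or crosses $D$ during $[0,T_0+T]$. Let $\nu$ be the image of the volume of the orbits that cross $D$ in this period, under the first crossing map.

Color the leaves with an absolute number of colors, so that the squares $2Q$ of one color are disjoint. Treat the colors one after another during $I_1$. For a leaf $Q$, divide $1.2Q\setminus1.1Q$ into concentric frames of width $C2^{-k}|Q|$. By (iii), at most $C2^{k/2}$ of them meet a mark. Among the others, choose one with mass at most $C2^{-k}\nu(2Q)$. Call the square inside it the {\em core} of $Q$. Contract the core horizontally towards the abscissa of $x_Q$, with the cutoff in the frame.

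Then replace the marks and $\nu$ by their images, discarding the mass in the frames. Each mark has been moved affinely or not at all. Points move only inside the squares $2Q$, so (iii) persists with larger absolute constants, and we can go on to the next color.

Say that a point is {\em caught} by the last leaf whose core contained it. All points of $D$ that avoid the frames are caught. A point caught by $Q$ is now in the core of $Q$, very near the vertical line through $x_Q$. During $I_2$, contract vertically towards $x_Q$ the part of the core within $|Q|/1000$ of that line. Take the support within $|Q|/500$ of the line and inside the union of the core and its frame. These supports are disjoint, by the choice of the representatives.

For large $L$, the points caught by $Q$ end in $\frac12b_Q$, where $b_Q$ is the $|\cdot|_{t_2}$-ball of center $x_Q$ and radius $\theta\rho(t_2)|Q|$. Each mark is either caught as a whole and moved affinely, or disjoint from all these supports. The discarded mass is at most $C2^{-k}<\eta$.

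Finally, let $Q$ be a leaf with $x_Q$ nonterminal. One of its marks is caught, at the latest the one at the crossing of $D$. Stop the tube shortly before the first mark that is caught. In the tube, apply the field $(B_t-\eps I)(v-x_Q)$ on $x_Q+|Q|E_t$, cut off inside $x_Q+2|Q|E_t$. The tubes are disjoint from each other and from the contractions. For small $\phi$, Lemma \ref{box} realizes all of this by an $\eps$-perturbation, with the required $C^0$ size and support.

\step{Step 5: the new dynamics.}
If $x_Q$ is terminal, then all orbits caught by $Q$ come within $\delta$ of $O$. Otherwise $b_Q$ is sent into $\frac12b_{Q'}$ for some leaf $Q'$. This map is a composition of affine maps with a holonomy that is affine in the limit $\phi\to0$. So it is a contraction for the norms whose unit balls are $b_Q$ and $b_{Q'}$. There are finitely many leaves. Hence every caught orbit either reaches a terminal leaf, or enters a cycle of leaves and converges to a sink.

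It remains to check that most orbits are unperturbed until their first crossing of $D$. This can fail only in three ways.
\begin{itemize}
\item The initial point lies in $Y_{[0,N_0]}(\Sigma)$. These points have volume less than $\eta$.
\item During $[-T-2,T_0+T]$, its orbit crosses $\Sigma$ within $O(\phi)$ of $\partial D$. The volume of these points tends to $0$ with $\phi$.
\item It lies in $Y_{[0,T+2]}(x_Q+C|Q|E_j)$ for some leaf $Q$ and some $j$. These ellipses fill a fraction at most $C\sum a_j$ of each disc, and the flow boxes $Y_{[0,T+2]}(\Sigma)$ cover each point at most $302$ times. By \eqref{sum}, the volume is less than $\eta$ for small $\theta$.
\end{itemize}
Orbits of $Y$ that meet $O$ by time $T_0+T$ still come within $\delta$ of $O$. This completes the proof.
\end{proof}

We now deal with the volume that comes near a hyperbolic set.

\begin{lemma}\label{sides}
Let $X$ be generic, and let $K$ be a nonsingular hyperbolic set of saddle type. For every $\kappa>0$ there are $\rho>0$ and a compact set $\mathcal W\subset W^+(X)$ with the following property. For each $z\in K$, each half of the strong unstable curve of radius $\kappa$ at $z$ contains the center of a $\rho$-ball lying in $\mathcal W$.
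\end{lemma}

\begin{proof}
By compactness it suffices to show that each half meets $W^+$. If one does not, the limits of its iterates form a compact invariant set of pairs (point, side) whose whole unstable half-leaf misses $W^+$. Take a recurrent pair, and call its side positive. By Theorem \ref{sep}, its point is not periodic.

So its close returns to a small section, with the same side, lie on distinct stable curves and accumulate on the initial one. Hence there are two close returns $a,b$, with $b$ later than $a$ and on the negative side of $a$. The return map is expanding and preserves the unstable orientation. So the periodic orbit shadowing the segment from $a$ to $b$ has a stable curve that crosses the positive half-leaf of $a$. The iterates of this half-leaf then accumulate on a separatrix. That separatrix meets the open invariant set $W^+$, a contradiction.
\end{proof}

Let $X$ be generic. By Theorem \ref{sep}, both separatrices of a saddle singularity $\sigma$ with $\dim W^u(\sigma)=1$ lie in $W^+$. So the union of all these manifolds $W^u(\sigma)$ with a suitable finite family of robust attractors is an attracting set, and it remains so if more robust attractors are added. We call a trapping region $V^+$ of such a set {\em admissible}. For $Y$ near $X$, every point of $V^+$ lies in $W^+(Y)$ or in the stable manifold of a saddle singularity. We say that $V^+$ is {\em large} if it contains a prescribed finite family of robust attractors.

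Define admissible regions $V^-$ in the same way for $-X$. Let $\Lambda(X)$ be the set of points whose orbit meets no admissible region. It is compact and invariant, it misses $W^+\cup W^-$, and it contains no singularity.

\begin{theorem}\label{kick}
Let $X$ be generic, let $\Gamma\subset\Lambda(X)$ be a hyperbolic set, and let $\eps,\eta>0$. Then $\Gamma$ has a compact neighborhood $U_\Gamma$ with the following property. For every large admissible $V^+$, there are a smooth $Y$ arbitrarily near $X$, an open set $O$ with $\overline O\cap V^+=\emptyset$, and $\delta>0$ such that:
\begin{enumerate}
\item $O$ contains every $Y$-orbit that stays in $U_\Gamma$.
\item If $\|Y'-Y\|_{C^0}<\delta$, there is a smooth field $Z$, supported in $O$, with $\|Z\|_{C^1}\leq C\eps$, such that the points whose forward $Y'$-orbit meets $\overline O$ but whose forward $(Y'+Z)$-orbit misses $V^+$ have volume at most $C\eta$.
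\end{enumerate}
The $C^0$ size of $Z$ can be made smaller than any number given in advance.
\end{theorem}

\begin{proof}
\step{Step 1: rectangles.}
Let $z\in\Gamma$. Apply Lemma \ref{sides} at a far iterate of $z$, and pull back a short curve in the stable direction. This gives curves in $W^+$ of fixed length, arbitrarily close to the local stable curve of $z$, on both sides. The same argument for $-X$ gives curves in $W^-$ near the unstable curve. So $z$ lies in arbitrarily small transversal rectangles with vertical sides in $W^+$ and horizontal sides in $W^-$.

In particular $\Gamma$ is transversally totally disconnected. Choose a finite disjoint union $\Sigma$ of small discs that meets every orbit of $\Gamma$ and whose boundary misses $\Gamma$. The return map $f$ is a local diffeomorphism near $\Gamma\cap\Sigma$. Cover $\Gamma\cap\Sigma$ by the interiors of much smaller rectangles as above, with union $R$. Put
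$$
S=\bigcap_{j\geq0}f^{-j}(R),\qquad K=\bigcap_{j\in\mathbb Z}f^{-j}(R).
$$
A small neighborhood of $\Gamma$ contains no attractor or repeller. Indeed, by the local product structure its basin would meet $\Gamma$. Hence $S\cap\partial R\subset W^-$, and $K\subset\inte R$ is a locally maximal hyperbolic set. Choose $U_\Gamma$ so small that the orbits staying in it meet $\Sigma$, and do so only in $\inte R$.

Let $0\leq h\leq1$ be smooth, supported in $R$, and equal to $1$ outside a thin neighborhood of $\partial R$. We take this neighborhood so thin that its closure meets $S$ only in $W^-$. Choose $\kappa$ so that $h=1$ within $2\kappa$ of $K$. Let $\mathcal W$ be given by Lemma \ref{sides}, and let $V^+$ be so large that its basin contains $\mathcal W$. All these properties persist for a smooth $Y$ near $X$, to which $f,S,K$ now refer.

\step{Step 2: strips.}
Let $\mathcal L$ be the union of the local stable curves in $\Sigma$ through points of $S$. By (S3), they extend near $\mathcal L$ to an invariant foliation, given by the levels of a $C^1$ function $u$. Call a leaf {\em good} if its points reach $\inte\mathcal W$ while still following an orbit of $S$.

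By bounded distortion there is $\beta>0$ such that, for all small $w$, each point of $u(S)$ has on each side, within distance $w$, an interval of length $\beta w$ of good leaves. In particular $\mathcal L$ has zero area. Cutting at the midpoints of finitely many of these intervals, we cover $u(S)$ by disjoint open intervals of length at most $2w$. Their two end pieces of length $\beta w/2$ consist of good leaves. Let $0\leq\psi\leq w$ be supported in these intervals, equal to $w$ outside the end pieces, and with $|\psi'|\leq C/\beta$.

Choose $n_0$ so that $f^j(\mathcal L)$ is very near $K$ for $j\geq n_0$. Near $\mathcal L$ define
$$
\chi=(1-h\circ f^{-1})\prod_{j=0}^{n_0}h\circ f^j.
$$
On $\mathcal L$, outside a compact set $\Delta\subset W^-$, the function $\chi$ is locally constant with value $0$ or $1$. Consider a long run of consecutive crossings with $h>0$ that stays away from $\Delta$. Then $\chi=1$ at the first crossing of the run, and $\chi=0$ at the later ones for as long as the orbit follows $S$.

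\step{Step 3: the random push.}
Let $e$ be a smooth field in the unstable cones with $\frac12\leq du(e)\leq2$. Consider the field $\xi_t=\lambda(t)\,\chi\,\psi(u)\,e$ over a flow box of height $N$. The images of $e$ and of $\ker du$ stay uniformly transversal. So $\|D\xi_t\|_{v,t}\leq C'|\lambda|/\beta+O(w)$, with $C'$ independent of $N$. These flow boxes overlap only for orbits passing near $\Delta$, and at most $n_0+1$ times. There we add the perturbations.

Take $N$ large and then $w$ small. By Lemma \ref{box}, for each $\tau\in[0,4/\eta]$ we get an $\eps$-perturbation $Z_\tau$ with $\int\lambda=\tau$ and $C^0$ size $O(w)$.

Where $\chi=1$, an orbit of $\psi(u)e$ spends time at most $4$ outside the end pieces. Choose $\tau$ uniformly at random. Then a point of a strip with $\chi=1$ ends on a good leaf with probability at least $1-\eta$. It then reaches $\mathcal W$ with no further push. From $\mathcal W$ it enters $V^+$ in bounded time, even under perturbations of $C^0$ size $O(w)$. These conclusions concern bounded times, so they survive smoothing $Z_\tau$ and replacing $Y$ by any $Y'$ that is sufficiently $C^0$ close.

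\step{Step 4: the estimate.}
Let $O$ be the union of a slight enlargement of the flow boxes over the part of the strips where $\chi>0$, and a tiny neighborhood of the orbit of $K$. Then (1) holds, and $\overline O$ misses $V^+$.

Consider the union of the following sets: the orbit of $\mathcal L$ from time $-1$ on, the backward orbit of $\Delta$, and the finitely many repellers from which $\Delta$ comes. It is compact, and it has zero volume by (S2). Fix a neighborhood $\mathcal E$ of it with volume less than $\eta$. For small $w$ and $\delta$, every $Y'$-orbit that passes near $\Delta$ starts in $\mathcal E$. So does every orbit that starts during a run leading to $\overline O$.

Any other orbit that meets $\overline O$ first crosses $\Sigma$ at a point with $\chi=1$ in, or extremely near, a strip. Until then it has not met the support of $Z_\tau$. By Step 3, it reaches $V^+$ under $Y'+Z_\tau$ with probability at least $1-\eta$. Fubini's theorem gives a value of $\tau$ satisfying (2).
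\end{proof}

\begin{proof}[Proof of Theorem A]
For each $\eta>0$, the set of flows with $\m(W^+)>1-C\eta$ is open. So it suffices to find, for every generic $X$ and all $\eps,\eta>0$, an $\eps$-perturbation of $X$ in this set. We may assume that $M$ is not an attractor. Let $m=m(\eps)$.

Let $\Gamma_1$ be the union of the $m$-dominated orbits in $\Lambda(X)$. It is compact, and it is hyperbolic by (G3). Apply Theorem \ref{kick} to $\Gamma_1$. By compactness, for large admissible regions $V_1^\pm$ and all flows near $X$, every $m$-dominated orbit avoiding their interiors lies in $U_{\Gamma_1}$. Let $Y_1,O_1,\delta_1$ be given by the theorem. Choose an open set $O_1'$, with closure in $O_1$, that still satisfies (1). Then
$$
U_0=O_1'\cup\inte V_1^+\cup\inte V_1^-
$$
satisfies the hypothesis of Lemma \ref{round} for $Y_1$. Theorem \ref{trap} gives $\pi_1$ and a neighborhood $\mathcal V$ of $Y_1$.

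Take a generic $X_2\in\mathcal V$ very near $Y_1$. Let $\Gamma_2$ be the finite union of its periodic orbits in $\Lambda(X_2)$ of period at most $\pi_1+1$. Choose large admissible regions $V_2^\pm\supset V_1^\pm$ for $X_2$, containing all its other periodic orbits of such periods in their interiors. Theorem \ref{kick} gives a smooth $Y_2\in\mathcal V$ very near $X_2$, together with $O_2$ and $\delta_2$. We require its fields $Z$ to be much smaller than $\delta_1$ in the $C^0$ norm. Choose $O_2'$ as before.

Apply Theorem \ref{trap} to $Y_2$, with
$$
O=O_1'\cup O_2'\cup\inte V_2^+,\qquad V=V_2^-,
$$
and a very small $\delta$. The hypothesis on $V$ holds by (S2). We obtain a smooth $Y_3$ that equals $Y_2$ on $V_2^+$, except in a thin collar. Outside a set of volume $C\eta$, every point lies in $W^+(Y_3)$ or has a forward orbit meeting $O_1\cup O_2$.

Now let $Y_4=Y_3+Z_2$, where $Z_2$ is given by Theorem \ref{kick}(2) for $O_2$. Up to volume $C\eta$, the points whose orbit met $\overline{O_2}$ now enter $V_2^+$, so they lie in $W^+(Y_4)$. The other forward orbits are unchanged. By (S2), almost all of those that converge to a robust attractor accumulate on the whole of it. Such an attractor therefore misses $O_2$, and it is still a robust attractor of $Y_4$. Hence, outside a set of volume $C\eta$, every point lies in $W^+(Y_4)$ or has a forward orbit meeting $O_1$.

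Finally $\|Y_4-Y_1\|_{C^0}<\delta_1$, so Theorem \ref{kick}(2) for $O_1$ gives $Y_5=Y_4+Z_1$. This flow equals $Y_2$ on $V_1^+$, except in a thin collar. The same argument gives $\m(W^+(Y_5))>1-C\eta$. Since $Y_5$ is an $\eps$-perturbation of $X$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $X$ be generic, and let $H$ be a Lyapunov stable class containing a critical element $c$. If $c$ is a sink, then $H=c$. Otherwise $c$ is a saddle, and $H$ contains its separatrices. By Theorem \ref{sep}, $H$ meets the basin of a robust attractor, and hence the attractor itself. An attractor is a chain recurrence class, so it equals $H$.
\end{proof}

\begin{thebibliography}{APPV}

\bibitem[AA]{AA} F. Abdenur, M. Andersson, Ergodic theory of generic continuous maps, {\em Comm. Math. Phys.} 318 (2013).

\bibitem[AAPP]{AAPP} J. F. Alves, V. Ara\'ujo, M. J. Pacifico, V. Pinheiro, On the volume of singular-hyperbolic sets, {\em Dyn. Syst.} 22 (2007).

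\bibitem[A]{A} A. Araujo, {\em Exist\^encia de atratores hiperb\'olicos para difeomorfismos de superf\'{\i}cies}, thesis, IMPA, 1987.

\bibitem[APPV]{APPV} V. Ara\'ujo, M. J. Pacifico, E. R. Pujals, M. Viana, Singular-hyperbolic attractors are chaotic, {\em Trans. Amer. Math. Soc.} 361 (2009).

\bibitem[AMS]{AMS} A. Arbieto, C. Morales, B. Santiago, On Araujo's theorem for flows, arXiv:1307.5796.

\bibitem[ARS]{ARS} A. Arbieto, A. Rojas, B. Santiago, Existence of attractors, homoclinic tangencies and singular-hyperbolicity for flows, arXiv:1308.1734.

\bibitem[AB]{AB} A. Avila, J. Bochi, A generic $C^1$ map has no absolutely continuous invariant probability measure, {\em Nonlinearity} 19 (2006).

\bibitem[BDD]{BDD} P. Binev, W. Dahmen, R. DeVore, Adaptive finite element methods with convergence rates, {\em Numer. Math.} 97 (2004).

\bibitem[BV]{BV} J. Bochi, M. Viana, The Lyapunov exponents of generic volume-preserving and symplectic maps, {\em Ann. of Math.} 161 (2005).

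\bibitem[BC]{BC} C. Bonatti, S. Crovisier, R\'ecurrence et g\'en\'ericit\'e, {\em Invent. Math.} 158 (2004).

\bibitem[BGY]{BGY} C. Bonatti, S. Gan, D. Yang, Dominated chain recurrent class with singularities, arXiv:1106.3905.

\bibitem[BLY]{BLY} C. Bonatti, M. Li, D. Yang, On the existence of attractors, {\em Trans. Amer. Math. Soc.} 365 (2013).

\bibitem[BR]{BR} R. Bowen, D. Ruelle, The ergodic theory of Axiom A flows, {\em Invent. Math.} 29 (1975).

\bibitem[CY1]{CY1} S. Crovisier, D. Yang, Homoclinic tangencies and singular hyperbolicity for three-dimensional vector fields, arXiv:1702.05994.

\bibitem[CY2]{CY2} S. Crovisier, D. Yang, Robust transitivity of singular hyperbolic attractors, arXiv:2001.07293.

\bibitem[GY]{GY} S. Gan, D. Yang, Morse--Smale systems and horseshoes for three dimensional singular flows, arXiv:1302.0946.

\bibitem[H]{H} S. Hayashi, Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows, {\em Ann. of Math.} 145 (1997).

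\bibitem[K]{K} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, {\em Publ. Math. IH\'ES} 51 (1980).

\bibitem[LLL]{LLL} M. Li, C. Liang, X. Liu, A closing lemma for non-uniformly hyperbolic singular flows, {\em Comm. Math. Phys.} 405 (2024).

\bibitem[LY]{LY} Z. Lian, L.-S. Young, Lyapunov exponents, periodic orbits, and horseshoes for semiflows on Hilbert spaces, {\em J. Amer. Math. Soc.} 25 (2012).

\bibitem[M]{M} C. A. Morales, Existence of attractors for three-dimensional flows, arXiv:1405.5069.

\bibitem[PP]{PP} J. Palis, C. Pugh, Fifty problems in dynamical systems, in {\em Dynamical Systems, Warwick 1974}, Lecture Notes in Math. 468, Springer, 1975.

\bibitem[PT]{PT} J. Palis, F. Takens, {\em Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge Univ. Press, 1993.

\bibitem[Po]{Po} R. Potrie, Generic bi-Lyapunov stable homoclinic classes, {\em Nonlinearity} 23 (2010).

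\bibitem[Pu]{Pu} C. Pugh, The closing lemma, {\em Amer. J. Math.} 89 (1967).

\bibitem[WX]{WX} L. Wen, Z. Xia, $C^1$ connecting lemmas, {\em Trans. Amer. Math. Soc.} 352 (2000).

\end{thebibliography}

\end{document}
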